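\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\algo}[2]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{#1}\begin{description}#2\end{description}\end{minipage}}\par\medskip}

\title{Universal methods and optimal evaluation complexity -- every order of derivatives, every degree of smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

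\begin{document}
\maketitle

\begin{abstract}
Regularization methods that use $p$ derivatives find an $\epsilon$-critical point of a nonconvex objective of smoothness $\nu$ in $\cO(\epsilon^{-\nu/(\nu-1)})$ evaluations, provided $\nu\le p+1$. We determine the dimension-free evaluation complexity, up to constant factors, for every $p\ge1$ and every real $\nu\ge2$, with and without convex constraints. Without constraints, a parameter-free second-order method attains the above bound on the whole range $2\le\nu\le4$, and a first-order method attains $\cO(\epsilon^{-(3\nu-2)/(2\nu-2)})$ on the same range. At $\nu=4$, this removes the logarithmic factors from the best known bounds of order $\epsilon^{-4/3}$ and $\epsilon^{-5/3}$. We then show that no further gain is possible, even with randomization. In particular, if $p\ge3$, or if bound constraints are present, no amount of smoothness improves on $\epsilon^{-(p+1)/p}$.
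\end{abstract}

\section{Introduction}

This paper is concerned with the cost of approximately solving
\begin{equation}\label{prob}
\min_{x\in\cF}f(x),
\end{equation}
for a smooth nonconvex $f:\R^n\to\R$ and a known closed convex set $\cF$, starting from $x_0\in\cF$ with $f(x_0)-\inf_\cF f\le\Delta$. A point $x\in\cF$ is \emph{$\epsilon$-critical} if
\[
\pi_f(x):=\|P_\cF[x-\nabla f(x)]-x\|\le\epsilon,
\]
where $P_\cF$ is the Euclidean projection; when $\cF=\R^n$, this reads $\|\nabla f(x)\|\le\epsilon$. An \emph{evaluation of order $p$} returns $f$ and its first $p$ derivatives at one point. We let the smoothness vary independently of $p$. For real $\nu\ge2$ and $q=\lfloor\nu\rfloor$, let $\cK_\nu$ be the class of $f\in C^\infty(\R^n)$ such that, for all $x$ and $y$,
\begin{equation}\label{class}
\|\nabla^jf(x)\|\le1\quad(2\le j\le q),\qquad \|\nabla^qf(x)-\nabla^qf(y)\|\le2\|x-y\|^{\nu-q}.
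\end{equation}
Tensors are measured in the multilinear operator norm. The classes shrink as $\nu$ grows; $\nu=3$ corresponds to Lipschitz Hessians and $\nu=4$ to Lipschitz third derivatives. We show that the best possible dimension-free number of evaluations of order $p$ on $\cK_\nu$ is of exact order $\Delta\epsilon^{-e}$, where
\begin{equation}\label{exponent}
e=\begin{cases}
\dfrac{\mu}{\mu-1},\quad \mu=\min\{\nu,p+1\}, &\text{for general $\cF$ and $p\ge1$},\\[2ex]
\dfrac{\mu}{\mu-1},\quad \mu=\min\{\nu,\max\{p+1,4\}\}, &\text{for $\cF=\R^n$ and $p\ge2$},\\[2ex]
\dfrac{3\mu-2}{2\mu-2},\quad \mu=\min\{\nu,4\}, &\text{for $\cF=\R^n$ and $p=1$}.
\end{cases}
\end{equation}
The precise statement is Theorem~\ref{main}, and Table~\ref{tab} displays the exponents.

Let us place this result among earlier ones. Cubic regularization needs $\cO(\epsilon^{-3/2})$ evaluations \cite{NP}, and its $p$th order extension $\cO(\epsilon^{-(p+1)/p})$ \cite{BGMST}. Building on \cite{GN}, Cartis, Gould and Toint \cite{CGT} proved the following, which is our starting point. If $\nabla^pf$ is H\"older continuous with exponent $\beta\in(0,1]$ (or $\beta=0$ when $p\ge2$), then their ARp algorithm, with any regularization power $r\ge p+\beta$, $r>p$, finds an $\epsilon$-critical point of \eqref{prob}, for $\epsilon\le1$, in
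\begin{equation}\label{cgt}
\cO\left(\Delta\,\epsilon^{-\frac{p+\beta}{p+\beta-1}}+|\log\epsilon|+1\right)
\end{equation}
evaluations of order $p$. The constant depends only on $p$, $\beta$, $r$, the H\"older constant and the algorithm's parameters, and $\beta$ need not be known. For $\beta=1$, the bound is sharp \cite{CGT20} and optimal among all algorithms \cite{CDHS1}. These lower bounds weaken, however, as soon as more derivatives are assumed bounded: on $\cK_\nu$ with integer $\nu$, the bound of \cite{CDHS1} is $\epsilon^{-\nu/(\nu-1)}$, whose exponent tends to one.

Smoothness beyond $p+1$ is known to help in some unconstrained cases. For $p=2$, Nesterov \cite{Nes} obtained third-order rates from Hessians on convex problems. On nonconvex ones, finite differences give $\cO(n^{1/p'}\epsilon^{-(p'+1)/p'})$ evaluations of order $p'-1$ when $\nabla^{p'}f$ is Lipschitz \cite{DG}. The closest work to ours is that of He and Zhang \cite{HZ}, whose proximal Newton method attains $\epsilon^{-4/3}$, up to logarithmic factors and independently of $n$, when the second and third derivatives are Lipschitz. Here we remove the logarithmic factors and extend the case $p=2$ of \eqref{cgt} from $\beta\in[0,1]$ to $\beta\in[0,2]$, using one method that knows neither the exponent nor any Lipschitz constant.

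For $p=1$, the exponent in \eqref{exponent} is attained in \cite{LL} for $\nu=3$ and in \cite{MT} for $\nu\le3$. For $\nu=4$, the best bound we know of is $\cO(\epsilon^{-5/3}|\log\epsilon|)$ \cite{guilty,XJC}. Improving on \cite{CDHS2}, Zhou \cite{Zhou} proved the lower bounds $\epsilon^{-7/4}$ for $\nu=3$ and $\epsilon^{-5/3}$ for $\nu\ge4$. They were extended to randomized methods in \cite{Z1,Z2}, and \cite{Z2} leaves the remaining logarithm open. We remove it, and we also cover non-integer $\nu$.

For $p\ge2$ and $\nu>p+1$, we are not aware of any lower bound beyond that of \cite{CDHS1}. Ours show that the gains just described are the only ones. With three or more derivatives, or with bound constraints, ARp is optimal however smooth the objective is.

Section~2 presents the algorithm and Section~3 bounds its complexity. Section~4 proves the lower bounds. Section~5 combines and discusses the results.

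\section{A universal framework for unconstrained problems}

In Sections 2 and 3, $\cF=\R^n$ and $f\in C^2(\R^n)$. The algorithm maintains a radius $\delta_k$ and works with a rescaled objective, for which both the radius and the required accuracy equal one.

\algo{Algorithm 2.1: The outer iteration.}{
\item[Step 0: Initialization.] Given $x_0$, $\delta_0>0$ and $\epsilon>0$, set $\eta=2^{-14}$ and $k=0$. Select Procedure N or Procedure G.
\item[Step 1: Scaling.] Let $h(s)=[f(x_k+\delta_ks)-f(x_k)]/(\epsilon\delta_k)$.
\item[Step 2: Trial steps.] Apply the procedure to $h$. If it stops at a point $s$, so that $\|\nabla h(s)\|\le1$, terminate with $x_k+\delta_ks$. Otherwise it returns at most four trial steps and an integer \emph{level} $\ell_k\ge0$.
\item[Step 3: Acceptance and radius update.] Let $s_k$ be the trial step with the least value of $h$. If
\begin{equation}\label{accept}
h(s_k)\le-\eta\,2^{\ell_k},
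\end{equation}
set $x_{k+1}=x_k+\delta_ks_k$ and $\delta_{k+1}=\delta_k$. Otherwise set $x_{k+1}=x_k$ and $\delta_{k+1}=\delta_k/2$. Increase $k$ by one and go to Step 1.}

Iteration $k$ is \emph{successful} if \eqref{accept} holds, and \emph{unsuccessful} if it fails. The first procedure uses Hessians. For a positive definite $A$, a vector $s$ and a symmetric matrix $X$, we write $\|s\|_A=(s^TAs)^{1/2}$ and $\|X\|_A=\|A^{-1/2}XA^{-1/2}\|$. We also set
\[
E(s)=\nabla^2h(s)-\nabla^2h(0),\qquad c_\ell=4^{-\ell-3}.
\]

\algo{Procedure N: Trial steps from Hessians.}{
\item[N0: Curvature.] If $z^T\nabla^2h(0)z<-1$ for some unit vector $z$, return $\pm z$ with level $0$. Otherwise set $A=\nabla^2h(0)+2I$, $u_0=0$ and $\ell=0$.
\item[N1: Newton direction.] If $\|\nabla h(u_\ell)\|\le1$, stop at $u_\ell$. Otherwise set
\[
d_\ell=-A^{-1}(\nabla h(u_\ell)+2u_\ell),\qquad w_\ell=d_\ell/\|d_\ell\|_A.
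\]
\item[N2: Hessian test.] If $\|E(w_\ell)\|_A>2^{\ell+2}$, choose $\varsigma=\pm1$ and $z$ with $\|z\|_A=1$ and $\varsigma z^TE(w_\ell)z=-\|E(w_\ell)\|_A$. Return $\varsigma w_\ell\pm z$ and $-\varsigma w_\ell$ with level $\ell$.
\item[N3: Length test.] If $\|d_\ell\|_A>c_\ell$, return $u_\ell+c_\ell w_\ell$ with level $\ell$. Otherwise set $u_{\ell+1}=u_\ell+d_\ell$, increase $\ell$ by one and go to N1.}

Since $A\succeq I$, we have $\|s\|\le\|s\|_A$ and $\|X\|_A\le\|X\|$. Hence $\|u_\ell\|\le\sum_jc_j=1/48$, and so $d_\ell\ne0$ in N1. The second procedure uses only values and gradients, together with a Lipschitz constant $L_1$ of $\nabla f$.

\algo{Procedure G: Trial steps from gradients.}{
\item[G0: Set-up.] Let $J\ge1$ be the least integer with $\Lambda:=4^J\ge2L_1\delta_k/\epsilon$. Let $\cB=\{s:\|s\|\le1/12\}$, $\phi_0=h$ and $u_0=0$.
\item[G1: Stages.] For $i=1,\dots,J$, let $\phi_i(s)=\phi_{i-1}(s)+\frac12 4^{i-1}\|s-u_{i-1}\|^2$, $N_i=18\cdot2^{J-i}$ and $v_0=z_0=u_{i-1}$. For $t=0,\dots,N_i-1$, with $\theta_t=2/(t+2)$, compute
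\[
y_t=(1-\theta_t)v_t+\theta_tz_t,\qquad z_{t+1}=P_\cB[z_t-\nabla\phi_i(y_t)/(\theta_t\Lambda)],
\]
and let $v_{t+1}$ be whichever of $v_t$ and $(1-\theta_t)v_t+\theta_tz_{t+1}$ has the smaller value of $\phi_i$. Set $u_i=v_{N_i}$.
\item[G2: Termination test.] If $\|\nabla h(u_J)\|\le1$, stop at $u_J$. Otherwise set $u_{J+1}=P_\cB[u_J-\nabla\phi_J(u_J)/\Lambda]$.
\item[G3: Convexity test.] If, for some step $t$ of some stage $i$ and some $v\in\{v_t,u_{i+1}\}$,
\begin{equation}\label{guilty}
\phi_i(v)<\phi_i(y_t)+\nabla\phi_i(y_t)^T(v-y_t),
\end{equation}
return $v\pm z$ and $v\pm z/2$, where $z=(y_t-v)/\|y_t-v\|$. Otherwise return $u_1$. In both cases the level is $0$.}

\begin{remark}
We indicate where these ingredients come from.
\begin{itemize}
\item[(a)] Procedure N has the architecture of \cite{HZ}: Newton steps on a proximal function, a test on the relative change of the Hessian, and three trial points when the test fails. The new element is that the test is made along each normalized direction $w_\ell$, with a threshold that doubles with $\ell$. A long inner loop is then paid for by a proportionally large decrease, as \eqref{accept} demands, and no logarithmic factor arises.
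\item[(b)] Procedure G combines the ``convex until proven guilty'' principle of \cite{guilty} with the accumulating regularization of \cite{AZ,LOZ}. Each stage is a monotone form of the accelerated method of \cite{AT}.
\end{itemize}
\end{remark}

\section{Worst-case complexity analysis}

\subsection{Some preliminary properties}

We measure smoothness by \emph{second} differences of the Hessian,
\[
\omega(\delta)=\sup\left\{\|\nabla^2f(x+s)+\nabla^2f(x-s)-2\nabla^2f(x)\|:\ x\in\R^n,\ \|s\|\le\delta\right\}.
\]
\begin{description}
\item[A.1] $f(x_0)-\inf f\le\Delta$, and $\delta_*\,\omega(\delta_*)\le\epsilon/16$ for some $\delta_*>0$.
\item[A.2] $f(x_0)-\inf f\le\Delta$, and $\omega(\delta)\le L\delta^\beta$ for all $\delta>0$, for some $L>0$ and $\beta\in[0,2]$.
\end{description}
A.2 implies A.1 with $\delta_*=(\epsilon/16L)^{1/(1+\beta)}$. A.2 holds if $\nabla^2f$ is H\"older continuous with exponent $\beta\le1$. It also holds if $\nabla^3f$ is H\"older continuous with exponent $\beta-1\in[0,1]$, because the second difference equals $\int_0^1(\nabla^3f(x+ts)-\nabla^3f(x-ts))[s]\,dt$. In particular,
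\begin{equation}\label{omegaK}
f\in\cK_\nu\quad\Longrightarrow\quad\omega(\delta)\le4\delta^{\min\{\nu,4\}-2}.
\end{equation}

\begin{lemma}\label{chord}
If $\|x-y\|\le2\delta$ and $t\in[0,1]$, then
$\|\nabla^2f((1-t)x+ty)-(1-t)\nabla^2f(x)-t\nabla^2f(y)\|\le\omega(\delta)$.
\end{lemma}
\begin{proof}
Call this matrix $D(t)$ and let $t_*$ maximize $\|D(t)\|$. By symmetry we may assume $t_*\le1/2$. Since $D(0)=0$, we have $\|D(2t_*)-2D(t_*)\|\le\omega(\delta)$. Thus $2\|D(t_*)\|\le\omega(\delta)+\|D(t_*)\|$.
\end{proof}

Let $\tau=1/16$. If $\delta_k\le\delta_*$, then all second differences of $\nabla^2h$ with steps of norm at most one are bounded by $\tau$. Lemma~\ref{chord} then applies to $h$, with bound $\tau$, on segments of length at most two. Moreover, for $\|s\|\le1$,
\begin{equation}\label{sym}
h(u+s)+h(u-s)-2h(u)=\int_0^1(1-t)\,s^T[\nabla^2h(u+ts)+\nabla^2h(u-ts)]s\,dt\le s^T\nabla^2h(u)s+\frac\tau2.
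\end{equation}
The next lemma shows that the errors do not accumulate along a path of geometrically decreasing steps.

\begin{lemma}\label{jensen}
Assume A.1 and $\delta_k\le\delta_*$. If $\|w_j\|\le1$ and $0\le t_j\le2^{-j-1}$ for $0\le j\le\ell$, then
\[
\Big\|E\Big(\sum_{j=0}^\ell t_jw_j\Big)-\sum_{j=0}^\ell t_jE(w_j)\Big\|\le2\tau.
\]
\end{lemma}
\begin{proof}
Let $z_j=2^j\sum_{i=j}^\ell t_iw_i$, so that $\|z_j\|\le1$ and $z_{\ell+1}=0$. As $z_j$ is the midpoint of $2^{j+1}t_jw_j$ and $z_{j+1}$,
\[
\|E(z_j)-\tfrac12E(2^{j+1}t_jw_j)-\tfrac12E(z_{j+1})\|\le\tau/2.
\]
Lemma~\ref{chord} and $E(0)=0$ give $\|E(2^{j+1}t_jw_j)-2^{j+1}t_jE(w_j)\|\le\tau$. Hence $\|E(z_j)-2^jt_jE(w_j)-\frac12E(z_{j+1})\|\le\tau$. Multiply by $2^{-j}$ and sum over $j$.
\end{proof}

\subsection{The case when Hessians are available}

\begin{lemma}\label{Ncost}
Procedure N ends with $\ell\le1+\frac14\log_2(2+\delta_k\|\nabla^2f(x_k)\|/\epsilon)$, and iteration $k$ uses at most $2\ell+5$ evaluations of order two.
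\end{lemma}
\begin{proof}
If the procedure moves from $\ell$ to $\ell+1$, then
$1<\|\nabla h(u_\ell)\|\le\|Ad_\ell\|+2\|u_\ell\|\le\|A\|^{1/2}c_\ell+1/24$.
This implies $16^\ell\le\|A\|\le2+\delta_k\|\nabla^2f(x_k)\|/\epsilon$. Each value of $\ell$ costs two evaluations, and there are at most three trial steps.
\end{proof}

\begin{lemma}\label{Nsucc}
Assume A.1 and $\delta_k\le\delta_*$. With Procedure N, iteration $k$ either terminates the algorithm or is successful.
\end{lemma}
\begin{proof}
If the procedure returns in N0, then \eqref{sym} gives $h(z)+h(-z)\le-1+\tau/2$, and \eqref{accept} follows.

Suppose it returns in N2, and write $w=w_\ell$ and $\Theta=\|E(w)\|_A>2^{\ell+2}$. Since $\nabla^2h(0)\preceq A$ and $\|E(w)+E(-w)\|\le\tau$, we have $z^T\nabla^2h(\varsigma w)z\le1-\Theta+\tau$. Two applications of \eqref{sym} give
\[
h(\varsigma w+z)+h(\varsigma w-z)-2h(\varsigma w)\le1-\Theta+\tfrac32\tau,\qquad h(w)+h(-w)\le1+\tfrac12\tau.
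\]
Adding twice the second inequality to the first, we obtain
\[
h(\varsigma w+z)+h(\varsigma w-z)+2h(-\varsigma w)\le3+\tfrac52\tau-2^{\ell+2}\le-2^{\ell-1}.
\]
One of the trial steps therefore has $h\le-2^{\ell-3}$, and \eqref{accept} holds.

Finally, suppose it returns in N3. Then $\|E(w_j)\|_A\le2^{j+2}$ for all $j\le\ell$, and Lemma~\ref{jensen} yields
\begin{equation}\label{stable}
\Big\|E\Big(\sum_{j\le\ell}t_jw_j\Big)\Big\|_A\le\sum_{j\ge0}c_j2^{j+2}+2\tau=\frac14\qquad\text{whenever }0\le t_j\le c_j.
\end{equation}
If $\ell\ge1$, then the definition of $d_{\ell-1}$ gives
\[
\nabla h(u_\ell)+2u_\ell=\int_0^1E(u_{\ell-1}+td_{\ell-1})\,d_{\ell-1}\,dt.
\]
By \eqref{stable}, $\|d_\ell\|_A\le\frac14\|d_{\ell-1}\|_A\le c_\ell$, which contradicts the return in N3. Thus $\ell=0$ and $\nabla h(0)^Tw_0=-\|d_0\|_A<-c_0$. Taylor's formula and \eqref{stable} now give $h(c_0w_0)\le-c_0^2+\frac12\cdot\frac54c_0^2=-\frac38c_0^2\le-\eta$.
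\end{proof}

From now on, $\delta_{\min}=\min\{\delta_0,\delta_*/2\}$.

\begin{theorem}\label{Nthm}
Assume A.1 and let $M=\sup_k\|\nabla^2f(x_k)\|$. Then Algorithm 2.1 with Procedure N finds an $\epsilon$-critical point in at most
\[
\frac{5\Delta}{\eta\,\epsilon\,\delta_{\min}}+\left(1+\log_2\frac{\delta_0}{\delta_{\min}}\right)\left(7+\frac12\log_2\Big(2+\frac{\delta_0M}{\epsilon}\Big)\right)
\]
evaluations of order two.
\end{theorem}
\begin{proof}
By Lemma~\ref{Nsucc}, $\delta_k\ge\delta_{\min}$ for all $k$, so at most $\log_2(\delta_0/\delta_{\min})$ iterations are unsuccessful. Lemma~\ref{Ncost} bounds their cost, and that of the last iteration, by the second term. A successful iteration costs at most $2\ell_k+5\le5\cdot2^{\ell_k}$ evaluations and reduces $f$ by at least $\eta2^{\ell_k}\epsilon\delta_{\min}$. Summing these reductions gives the first term.
\end{proof}

\begin{corollary}\label{Ncor}
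Assume A.2. As $\epsilon\to0$, Algorithm 2.1 with Procedure N uses at most
\[
\frac{10\,(16L)^{\frac1{1+\beta}}}{\eta}\,\Delta\,\epsilon^{-\frac{2+\beta}{1+\beta}}+\cO(|\log\epsilon|^2)
\]
evaluations. If $\|\nabla^2f\|\le L_1$, the constant in the last term depends only on $L_1$, $L$, $\beta$ and $\delta_0$.
\end{corollary}
\begin{proof}
For small $\epsilon$, $\delta_{\min}=\frac12(\epsilon/16L)^{1/(1+\beta)}$. It remains to see that $M$ is at most polynomial in $1/\epsilon$ when no bound $L_1$ is assumed. A successful iteration moves by at most $2\delta_k$ and reduces $f$ by at least $\eta\epsilon\delta_k$, so $\|x_k-x_0\|\le2\Delta/(\eta\epsilon)$. Let $M_0$ bound $\|\nabla^2f\|$ on the unit ball around $x_0$. For $\|s\|\ge1$, Lemma~\ref{chord} with $t=1/\|s\|$ gives $\|\nabla^2f(x_0+s)\|\le\|s\|(2M_0+L\|s\|^\beta)$.
\end{proof}

\subsection{The case when only gradients are available}

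\begin{lemma}\label{Gsucc}
Assume A.1, that $\nabla f$ is $L_1$-Lipschitz, and that $\delta_k\le\delta_*$. With Procedure G, iteration $k$ either terminates the algorithm or is successful.
\end{lemma}
\begin{proof}
Suppose that the procedure does not stop in G2. Each $\nabla\phi_i$ is Lipschitz with constant $\Lambda/2+\Lambda/3\le\Lambda$. Let $r_i=\|u_i-u_{i-1}\|$. The monotonicity of the stages (for $i<J$) and the descent property of the projected gradient step (for $i=J$) give
\begin{equation}\label{mono}
\phi_i(u_{i+1})+\tfrac12 4^ir_{i+1}^2\le\phi_i(u_i),\qquad0\le i\le J.
\end{equation}
Consequently $\phi_i(u_i)\le0$ for $i\le J$. Since $h\le\phi_i$, every point $v$ tested in G3 has $h(v)\le0$.

Assume first that \eqref{guilty} holds, and let $\varphi(t)=h(v+tz)$. As $\nabla^2\phi_i\succeq\nabla^2h+I$ and $\cB$ has diameter $1/6$, there is $t_0\in[0,1/6]$ with $\varphi''(t_0)<-1$. By Lemma~\ref{chord}, there is a cubic polynomial $P$ with $|\varphi''-P''|\le\tau$ on $[-1,1]$. Since $P''$ is affine, $P''(\varsigma/6)<-1+\tau$ for one of the signs $\varsigma=\pm1$. The expression $\frac13g(\varsigma)+\frac23g(-\varsigma/2)-g(0)$ equals $\frac14P''(\varsigma/6)$ for $g=P$. For $g=\varphi-P$, it is at most $\tau/4$ by Taylor's formula. Hence
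\[
\tfrac13\varphi(\varsigma)+\tfrac23\varphi(-\varsigma/2)\le h(v)-\tfrac14+\tfrac\tau2\le-\eta,
\]
and \eqref{accept} holds.

Assume now that \eqref{guilty} never holds. Fix a stage $i$ and let $w=u_{i+1}$, $D_t=\phi_i(v_t)-\phi_i(w)$, and let $l_t$ be the linearization of $\phi_i$ at $y_t$. Note that $D_t\ge0$ by \eqref{mono}. The point $z_{t+1}$ minimizes the strongly convex function $l_t(\cdot)+\frac12\theta_t\Lambda\|\cdot-z_t\|^2$ over $\cB$. Therefore
\begin{align*}
\phi_i(v_{t+1})&\le(1-\theta_t)l_t(v_t)+\theta_t\left[l_t(z_{t+1})+\tfrac12\theta_t\Lambda\|z_{t+1}-z_t\|^2\right]\\
&\le(1-\theta_t)l_t(v_t)+\theta_tl_t(w)+\tfrac12\theta_t^2\Lambda\left(\|w-z_t\|^2-\|w-z_{t+1}\|^2\right).
\end{align*}
Using $l_t\le\phi_i$ at $v_t$ and at $w$, we deduce
\[
(t+2)^2D_{t+1}\le t(t+2)D_t+2\Lambda\left(\|w-z_t\|^2-\|w-z_{t+1}\|^2\right).
\]
As $t(t+2)\le(t+1)^2$, summation gives $D_{N_i}\le2\Lambda(r_i+r_{i+1})^2/N_i^2$. Together with \eqref{mono} and the value of $N_i$, this yields $r_{i+1}\le(r_i+r_{i+1})/9$, that is, $r_{i+1}\le r_i/8$.

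If $h(u_1)>-\eta$, then \eqref{mono} gives $r_1<1/64$, so $\|u_{J+1}\|\le\frac87r_1<1/12$. The projection in G2 is then inactive, and
\[
\|\nabla h(u_J)\|=\Big\|4^J(u_J-u_{J+1})-\sum_{i=1}^J4^{i-1}(u_J-u_{i-1})\Big\|\le\frac87\sum_{i=1}^{J+1}4^{i-1}r_i\le\frac{16}7r_1<1.
\]
The procedure would then have stopped in G2. Thus $h(u_1)\le-\eta$.
\end{proof}

\begin{theorem}\label{Gthm}
Assume A.1 and that $\nabla f$ is $L_1$-Lipschitz. Then Algorithm 2.1 with Procedure G finds an $\epsilon$-critical point in
\[
\cO\left(\frac{\Delta}{\epsilon\,\delta_{\min}}\sqrt{1+\frac{L_1\delta_{\min}}\epsilon}+\sqrt{\frac{L_1\delta_0}\epsilon}+\log\frac{2\delta_0}{\delta_{\min}}\right)
\]
evaluations of order one, with an absolute constant. Under A.2, this is $\cO\big(\Delta\,\epsilon^{-\frac{4+3\beta}{2+2\beta}}\big)$ as $\epsilon\to0$, with a constant depending only on $L_1$, $L$ and $\beta$.
\end{theorem}
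\begin{proof}
Iteration $k$ costs $\cO(2^J)=\cO(\sqrt{1+L_1\delta_k/\epsilon})$ evaluations, and $\delta_k\ge\delta_{\min}$ by Lemma~\ref{Gsucc}. A successful iteration reduces $f$ by at least $\eta\epsilon\delta_k$. The ratio of cost to reduction decreases with $\delta_k$, which gives the first term. The other iterations have distinct radii $2^{-j}\delta_0\ge\delta_{\min}$, and summing their costs gives the other two terms.
\end{proof}

\section{Lower complexity bounds}

Throughout this section, $m=p+1$ and $\gamma=1/(38400p^2)$. The letters $C$ and $C_j$ denote constants that depend only on $p$, and on $p$ and $j$, respectively. Algorithms are measurable, may be randomized, and may evaluate the objective anywhere in $\R^n$.

\subsection{Hiding a chain in a tensor}

As in \cite{CDHS1}, we force the algorithm to discover a chain of $T$ variables one at a time. The functions used there are flat near the undiscovered variables, which makes their high derivatives large after scaling. We instead place the chain in the coefficients of a form of degree $p+1$.

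Let $T\ge2$ and $N=Td$, and split $\{1,\dots,N\}$ into consecutive blocks $I_1,\dots,I_T$ of size $d$. Let $j_1=1$ and $j_i\in I_i$. With $e_j$ the coordinate vectors of $\R^N$, consider
\begin{equation}\label{form}
F(x)=F_1(x)+\chi(x)\,(\cT+\cG)[a(x)]^m,\qquad
\cT=\sum_{i=1}^T\alpha_i\,e_{j_i}^{\otimes m}+\sum_{i=2}^T\alpha_i'\,e_{j_{i-1}}^{\otimes p}\otimes e_{j_i}.
\end{equation}
Here $F_1$, $\chi$ and $a:\R^n\to\R^N$ are fixed smooth maps with $\|a(x)\|\le\|x\|$, and the coefficients $\alpha_i,\alpha_i'$ do not depend on $d$. The unknowns are $j_2,\dots,j_T$ and the perturbation $\cG\in(\R^N)^{\otimes m}$.

We shall build three such families, with parameters $R\ge40$, $K\ge1$ and $\bar\nu$. For each, there will be $\rho,\xi>0$, \emph{independent of $d$}, such that the following hold whenever $\|\cG\|\le\xi$.
\begin{description}
\item[H.1] If $x\in\cF$ and $\pi_F(x)\le\gamma/2$, then $\|x\|\le\rho$ and $a_{j_T}(x)\ge1/2$.
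\item[H.2] $F(0)-\inf_\cF F\le CT/K$.
\item[H.3] $F$ is the sum of a quadratic whose Hessian has norm at most $CK^2$, and a function whose $j$th derivative has norm at most $C_jR^{\bar\nu-j}$ for every $j\ge2$.
\end{description}
The proof of the next lemma masks $\cT$ by a fixed Gaussian tensor. This device is used for first-order methods in \cite{Z2}, and for matrices in \cite{SER}.

\begin{lemma}\label{hide}
Assume H.1 and let $d$ be sufficiently large. For every algorithm that makes at most $T-2$ evaluations of order $p$, there is a function \eqref{form} with $\|\cG\|\le\xi$ on which it returns a $(\gamma/2)$-critical point with probability less than $1/2$.
\end{lemma}
\begin{proof}
Draw $j_2,\dots,j_T$ independently and uniformly from their blocks. Give $\cG$ independent centred Gaussian entries of variance $\sigma^2=\xi^2/(8N(m\log(1+4m)+3))$. The unit sphere has a $1/(2m)$-net with at most $(1+4m)^N$ points, and $\|\cG\|$ is at most twice the largest value of $|\cG|$ on $m$-tuples of net points. A union bound gives $\mathbb P(\|\cG\|>\xi)\le2e^{-3N}\le1/8$.

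We may assume that exactly $T-2$ evaluations are made, and we regard the output as query number $T-1$. Let $V_k$ be the span of the vectors $a(x)$ at the first $k$ queries. Let $\cS_k$ be the orthogonal complement of $(V_k^\perp)^{\otimes m}$ in the Frobenius inner product. In a derivative of order at most $p$ of $a\mapsto(\cT+\cG)[a]^m$, each term has at least one of its $m$ arguments equal to $a$. The first $k$ evaluations are therefore determined by $P_{\cS_k}(\cT+\cG)$, and we give this projection to the algorithm as its $k$th answer.

Fix the indices and the algorithm's random seed. The spaces $\cS_k$ increase, and each is determined by the earlier answers. By induction, given the first $k$ answers, the component of $\cG$ orthogonal to $\cS_k$ is still a centred isotropic Gaussian of variance $\sigma^2$. It follows that, for fixed tensors $\cT'$ and $\cR$, the law of the first $k$ answers for $\cT'+\cR+\cG$ has density
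\[
Z_\cR=\exp\left(\sigma^{-2}\langle P_{\cS_k}\cR,\cG\rangle-\tfrac12\sigma^{-2}\|P_{\cS_k}\cR\|_F^2\right)
\]
with respect to their law for $\cT'+\cG$. Denote these laws by $\mathbb P$ and $\mathbb Q$. We have $Z_\cR^2=Z_{2\cR}\exp(\sigma^{-2}\|P_{\cS_k}\cR\|_F^2)$ and $\mathbb E_{\mathbb Q}Z_{2\cR}=1$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{change}
\mathbb P(\mathcal A)\le e^{\Gamma/2}\,\mathbb Q(\mathcal A)^{1/2}
\end{equation}
for any event $\mathcal A$ determined by these answers on which $\|P_{\cS_k}\cR\|_F^2\le\Gamma\sigma^2$.

Let $\mathcal E_k$ be the event that $\|P_{V_k}e_{j_i}\|^2\le b_k/d$ for all $i>k$. We choose the $b_k$ recursively and independently of $d$, starting with $b_0=0$, for which $\mathcal E_0$ is certain. For $k\le T-2$, let $\cR$ collect the terms of $\cT$ that involve only $j_{k+1},\dots,j_T$. Then $\cT'=\cT-\cR$ depends only on $j_1,\dots,j_{k+1}$. For unit vectors $u_1,\dots,u_m$,
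\[
\|P_{\cS_k}(u_1\otimes\dots\otimes u_m)\|_F^2=1-\prod_l(1-\|P_{V_k}u_l\|^2)\le\sum_l\|P_{V_k}u_l\|^2.
\]
Since $d\sigma^2$ does not depend on $d$, we have $\|P_{\cS_k}\cR\|_F^2\le\Gamma_k\sigma^2$ on $\mathcal E_k$, for some $\Gamma_k$ independent of $d$.

Now let the indices and the seed be random again. Under $\mathbb Q$, $V_{k+1}$ is independent of $j_{k+2},\dots,j_T$. So $\mathbb E_{\mathbb Q}\|P_{V_{k+1}}e_{j_i}\|^2\le T/d$ for $i\ge k+2$, and Markov's inequality gives $\mathbb Q(\mathcal E_{k+1}^c)\le T^2/b_{k+1}$. Apply \eqref{change} to $\mathcal E_k\setminus\mathcal E_{k+1}$ and average, using Jensen's inequality. With $b_{k+1}=16T^4e^{\Gamma_k}$, we get $\mathbb P(\mathcal E_k\setminus\mathcal E_{k+1})\le1/(4T)$. Hence $\mathbb P(\mathcal E_{T-1})\ge3/4$.

On $\mathcal E_{T-1}$, the output $x$ satisfies $|a_{j_T}(x)|\le\|x\|\sqrt{b_{T-1}/d}$. If $d>4\rho^2b_{T-1}$ and $\|\cG\|\le\xi$, then H.1 shows that $x$ is not $(\gamma/2)$-critical. So, with probability at least $5/8$, we have $\|\cG\|\le\xi$ and the algorithm fails. The lemma follows by averaging.
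\end{proof}

Fix a smooth odd function $\hat\psi:\R\to[-1,1]$ with $0\le\hat\psi'\le1$, equal to the identity on $[-\frac12,\frac12]$ and constant near $\pm\infty$. Let $\psi(t)=R\hat\psi(t/R)$. Then $\psi(t)=t$ for $|t|\le20$, $|\psi(t)|\le\min\{|t|,R\}$ and $|\psi^{(j)}|\le C_jR^{1-j}$.

\subsection{The case when $p\ge3$}

Here $n=2N$ and $x=(w_1,\dots,w_N)$, with $w_j=(y_j,t_j)\in\R^2$. Every pair carries the same potential $W$, whose only critical point is the origin. At the hidden pairs, $\cT$ changes $W$ into a potential $U$, which a small force from the preceding link can push into a distant well. Let $\kappa=600\gamma=1/(64p^2)$.

\begin{lemma}\label{site}
Let $p\ge3$ and $R\ge40$, and write $w=(y,t)$ and $a=\psi(y)$. There are $B>0$, depending only on $p$, and a smooth $W:\R^2\to\R$, such that $W$ and $U=W-Ba^m$ have the following properties.
\begin{itemize}
\item[(i)] $W\ge0=W(0)$, $\|w\|\le CR^{p-2}\|\nabla W(w)\|$, and $\|\nabla^jW\|\le C_jR^{m-j}$ for $j\ge2$.
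\item[(ii)] $U\ge\kappa|a|^m-C$.
\item[(iii)] If $|\partial_tW|\le\gamma$ and $|y|\ge4$, then $\operatorname{sign}(y)\,\partial_yU\ge\frac12\psi'(y)|a|^p+4\gamma$.
\item[(iv)] If $|\partial_tW|\le\gamma$ and $-4\le y\le1$, then $\partial_yU\le\kappa/2-4p\kappa|y|^{p-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $b=\psi(t)$. In both cases below, $W-\frac\gamma2\|w\|^2$ is a combination of monomials in $R$, $a$ and $b$ of total degree at most $m$. This gives the derivative bounds in (i).

\emph{Odd $p$.} Take $B=8/\gamma$ and
\[
U=\frac{a^m}m-\frac{2a^p}p+\frac\gamma2\|w\|^2,\qquad\text{so that}\qquad\partial_yU=\psi'(y)a^{p-1}(a-2)+\gamma y.
\]
Since $m$ and $p-1$ are even, (ii) and (iii) are immediate. For $-4\le y\le1$ we have $\partial_yU\le-|y|^{p-1}+\gamma$, which gives (iv). Next,
\[
y\,\partial_yW=y\psi'(y)a^{p-1}((1+mB)a-2)+\gamma y^2.
\]
The first term can be negative only if $0<y<2/(1+mB)\le\gamma/4$, and it is then at least $-2y^3\ge-\gamma y^2/2$. Thus $w^T\nabla W(w)\ge\frac\gamma2\|w\|^2$, and (i) follows.

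\emph{Even $p$.} Now $p\ge4$. Take $B=2/m$ and
\[
W=2R^{p-3}(a^2-b)^2+\frac{b^p}{2p}+\frac\gamma2\|w\|^2.
\]
With $D=8R^{p-3}(a^2-b)$, we have
\[
\partial_yW=\psi'(y)aD+\gamma y,\qquad\partial_tW=\tfrac12\psi'(t)(b^{p-1}-D)+\gamma t,\qquad\partial_yU=\psi'(y)(aD-2a^p)+\gamma y.
\]
Collecting the terms that have the sign of $y$, and of $t$, gives
\[
|\partial_yW|\ge\gamma|y|-8R^{p-2}|t|,\qquad|\partial_tW|\ge\gamma|t|-4R^{p-2}|y|.
\]
In addition, $|\partial_yW|\ge\gamma|y|$ if $D\ge0$, while $t>0$ and $\partial_tW\ge\gamma t$ if $D<0$. These inequalities prove (i).

If $b\le a^2/2$, then $W\ge\frac12R^{p-3}a^4\ge\frac12|a|^m$. Otherwise $W\ge(a^2/2)^p/(2p)\ge\frac12|a|^m-C$. As $B\le2/5$, (ii) follows.

Assume now that $|\partial_tW|\le\gamma$. If $t<-1$, then $b<0<D$ and $\partial_tW\le\gamma t<-\gamma$, which is impossible. If $t>1$, the first term of $\partial_tW$ must be negative. Hence
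\begin{equation}\label{tfacts}
t\ge-1,\qquad\text{and}\qquad t>1\ \Longrightarrow\ D>b^{p-1}.
\end{equation}
Let $|y|\ge4$, so that $|a|\ge4$. If $b\le a^2/2$, then $D\ge4R^{p-3}a^2\ge4|a|^{p-1}$. Otherwise $t\ge b>8$, and \eqref{tfacts} gives $D>(a^2/2)^{p-1}\ge(2|a|)^{p-1}$. In both cases $D\ge3|a|^{p-1}$, which proves (iii).

Let $-4\le y\le1$, so that $a=y$. If $t>1$, then $D>0$ and so $b<16$. Hence $t=b\in[-1,16]$, $\psi'(t)=1$ and $|D-b^{p-1}|\le34\gamma$. If $y$ and $D$ are both negative, then $b>0$, so $D\ge-34\gamma$ and $yD\le136\gamma$. If they are both positive, then $b<y^2$, so $yD\le y^{2p-1}+34\gamma$. Thus $yD\le y^p+136\gamma$ in all cases, and
\[
\partial_yU\le-|y|^p+137\gamma\le-|y|^p+\kappa/4.
\]
Finally, comparing $|y|$ with $4p\kappa$ shows that $4p\kappa|y|^{p-1}\le|y|^p+(4p\kappa)^p\le|y|^p+\kappa/4$. This proves (iv).
\end{proof}

Let $a(x)=(\psi(y_1),\dots,\psi(y_N))$ and $\chi(x)=\hat\chi(\|x\|^2/\rho^2)$, where $\hat\chi:\R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. With the convention $a_{j_0}=1$, define
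\begin{equation}\label{famI}
F=\sum_{j=1}^NW(w_j)+\chi H+\chi\,\cG[a]^m,\qquad H=-\sum_{i=1}^T\left(Ba_{j_i}^m+\kappa a_{j_{i-1}}^pa_{j_i}\right).
\end{equation}
This has the form \eqref{form}, because $j_1$ is known.

\begin{lemma}\label{lemI}
For $p\ge3$ and $\cF=\R^n$, the family \eqref{famI} satisfies H.1--H.3 with $K=1$ and $\bar\nu=p+1$.
\end{lemma}
\begin{proof}
Let $F_0=\sum_jW(w_j)+H$, and take $\rho=C'TR^{2p}$ for a sufficiently large $C'\ge1$ depending only on $p$.

\emph{Derivatives.} Each summand of $F_0$ involves at most two variables, and each variable appears in at most four summands. By Cauchy--Schwarz, $\sum_jW(w_j)$ and $H$ thus have $j$th derivatives bounded by $C_jR^{m-j}$ for $j\ge2$. For $j\in\{0,1\}$ we have $\|\nabla^jH\|\le CTR^{m-j}$. Since $\|\nabla^j\chi\|\le C_j\rho^{-j}$ and $\rho\ge TR$, Leibniz's rule gives
\[
\|\nabla(\chi H)\|\le CTR^p,\qquad\|\nabla^j(\chi H)\|\le C_jR^{m-j}\quad(j\ge2).
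\]
On the support of $\chi$, we have $\|a\|\le2\rho$ and $\|\nabla^ja\|\le C_j\rho R^{-j}$. The $j$th derivative of $\chi\,\cG[a]^m$ is therefore bounded by $C_j\xi\rho^mR^{-j}$ for all $j\ge0$. Take $\xi$ to be a small multiple of $\rho^{-m}$, so that this term and its gradient are bounded by $\gamma/2$. This proves H.3.

\emph{Initial gap.} Young's inequality gives $\sum_i|a_{j_{i-1}}|^p|a_{j_i}|\le1+\sum_{i\ge1}|a_{j_i}|^m$. By Lemma~\ref{site}(i) and (ii), $F_0\ge-CT$. Hence $F\ge(1-\chi)\sum_jW(w_j)+\chi F_0-\gamma/2\ge-CT$. As $F(0)=0$, H.2 holds.

\emph{Critical points.} If $\|x\|\ge\rho$, then Lemma~\ref{site}(i) gives $\|\nabla F\|\ge\rho/(CR^{p-2})-CTR^p-\gamma/2>\gamma$, by the choice of $C'$. So $\|\nabla F(x)\|\le\gamma/2$ implies $\|x\|<\rho$, and then $\|\nabla F_0(x)\|\le\gamma$. Abbreviate $w_{j_i}$, $y_{j_i}$, $a_{j_i}$ to $w_i$, $y_i$, $a_i$, and set $a_{T+1}=0$. For $1\le i\le T$, we have $|\partial_tW(w_i)|\le\gamma$ and $|g_i|\le\gamma$, where
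\[
g_i=\partial_yU(w_i)-\kappa\psi'(y_i)\left(a_{i-1}^p+pa_i^{p-1}a_{i+1}\right).
\]
Let $i$ maximize $|y_i|$. If $|y_i|\ge4$, then $|a_{i\pm1}|\le|a_i|$, and Lemma~\ref{site}(iii) with $m\kappa\le1/2$ gives $|g_i|\ge4\gamma$, a contradiction. Thus $|y_i|<4$ and $a_i=y_i$ for all $i$. If some $y_i<1$, take the first such $i$. Then $a_{i-1}\ge1$, and Lemma~\ref{site}(iv) gives
\[
g_i\le\kappa/2-4p\kappa|y_i|^{p-1}-\kappa+4p\kappa|y_i|^{p-1}=-\kappa/2<-\gamma,
\]
again a contradiction. Hence $a_T\ge1$, which proves H.1.
\end{proof}

\subsection{The case when there are bound constraints}

Bounds on the variables can play the confining role of $W$, and they do so for every $p$.

\begin{lemma}\label{lemII}
Let $p\ge1$, $n=N$ and $\cF=[0,1]^N$. Define $F$ by \eqref{famI}, with scalar $w_j=y_j$, $W(y)=y^2/4$, $B=0$, and with $\kappa$ replaced by $1$. Then H.1--H.3 hold with $K=1$ and $\bar\nu=p+1$.
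\end{lemma}
\begin{proof}
The derivative estimates and the choices of $\rho$ and $\xi$ in Lemma~\ref{lemI} are unchanged. On $\cF$ we have $a=y$ and $H\ge-T$, which gives H.2. Since $P_\cF$ is nonexpansive and $y/2\in\cF$,
\[
\pi_F(y)\ge\|y\|/2-\|\nabla F(y)-y/2\|,
\]
which exceeds $\gamma$ if $\|y\|\ge\rho$. So $\pi_F(y)\le\gamma/2$ implies $\|y\|<\rho$ and $\pi_{F_0}(y)\le\gamma$. Suppose that $y_{j_i}<1-1/(4p)$ for some $i$, and take the first such $i$. Then
\[
\partial F_0/\partial y_{j_i}\le\tfrac12-(1-\tfrac1{4p})^p\le-\tfrac14,
\]
so that $\pi_{F_0}(y)\ge1/(4p)>\gamma$. This contradiction shows that $y_{j_T}\ge3/4$.
\end{proof}

\subsection{The case when $p=1$}

The next family uses the quartic potential of \cite{CDHS2} and, following the idea of \cite{Zhou}, stretches each link into a quadratic path. Let $n=N$, let $K\ge1$ be an integer, and let $T\ge K^2$ be a multiple of $K$. Set $v_0=K^{-1/2}$. For $i\ge1$, set $v_i=K^{-1/2}x_{j_i}$ if $K$ divides $i$, and $v_i=x_{j_i}$ otherwise. With $V(z)=16\int_0^z\psi(t)^2(\psi(t)-1)\,dt$, define $F=F_0+\cG[x]^2$, where
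\begin{equation}\label{famIII}
F_0(x)=\frac{K^2}2\sum_{i=1}^T(v_i-v_{i-1})^2+3K^2\!\!\sum_{j\notin\{j_1,\dots,j_T\}}\!\!x_j^2+\sum_{j\in I_K\cup I_{2K}\cup\dots\cup I_T}\!\!V(x_j).
\end{equation}
Adding and subtracting $3K^2\sum_ix_{j_i}^2$ shows that $F$ has the form \eqref{form}, with $a(x)=x$ and $\chi=1$.

\begin{lemma}\label{lemIII}
For $p=1$ and $\cF=\R^n$, this family satisfies H.1--H.3 with $\bar\nu=4$.
\end{lemma}
\begin{proof}
H.3 holds for $\xi\le1$, because $|V^{(j)}|\le C_jR^{4-j}$ for $j\ge2$. We have $V\ge-4/3$, $zV'(z)\ge-4\min\{z^2,1\}$ and $V(z)\ge-2z^2$. Each coordinate outside the chain thus contributes at least $x_j^2$ to both $F_0(x)$ and $x^T\nabla F_0(x)$. The first sum in \eqref{famIII} is a strictly convex quadratic in the $T$ chain coordinates. Hence there are $c>0$ and $\rho\ge1/c$, depending only on $T$ and $K$, such that both $F_0(x)$ and $x^T\nabla F_0(x)$ are at least $2c\|x\|^2$ when $\|x\|\ge\rho$.

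Choose $\xi\le\min\{1,c/2\}$ so small that $\cG[x]^2$ and its gradient are bounded by $\gamma/2$ for $\|x\|\le\rho$. For $\|x\|\ge\rho$, we then have $F\ge0$ and $\|\nabla F\|\ge1$. Since $F_0\ge-4T/(3K)$ and $F(0)=K/2\le T/K$, H.2 follows.

For H.1, we may now assume $\|\nabla F_0(x)\|\le\gamma$. Let $z_l=x_{j_{lK}}$ for $1\le l\le T/K$, with $z_0=1$ and $z_{T/K+1}=z_{T/K}$. Consider the direction in the chain coordinates that changes each $v_i$ at the rate $K^{-1/2}\max\{0,1-|i-lK|/K\}$. Its norm is at most $\sqrt3$, and the derivative of $F_0$ along it is
\[
g_l=2z_l-z_{l-1}-z_{l+1}+V'(z_l).
\]
Thus $|g_l|<1/4$. If the least $z_l$ were at most $-1/8$, we would have $g_l\le V'(z_l)<-1/4$ there. So all $z_l>-1/8$. If $l$ were the first index with $z_l<1/2$, then $g_l\le2z_l-\frac12+\frac18-8z_l^2\le-\frac14$. Hence $x_{j_T}=z_{T/K}\ge1/2$.
\end{proof}

\subsection{The resulting bounds}

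\begin{theorem}\label{lower}
Let $p\ge1$, $\nu\ge2$ and $\Delta>0$, and let $e$ be given by \eqref{exponent}. There is $c>0$, depending only on $p$ and $\nu$, such that the following holds for all sufficiently small $\epsilon$ and some dimension $n$. Any algorithm that makes at most $c\Delta\epsilon^{-e}$ evaluations of order $p$ returns an $\epsilon$-critical point with probability less than $1/2$ on some $f\in\cK_\nu$ with $f(0)-\inf_\cF f\le\Delta$. In the first case of \eqref{exponent}, $\cF$ can be taken to be a cube whose side depends on $\epsilon$.
\end{theorem}
\begin{proof}
In the three cases of \eqref{exponent} we use, respectively, Lemma~\ref{lemII}, Lemma~\ref{lemI} with $\max\{p,3\}$ in place of $p$, and Lemma~\ref{lemIII}. (An evaluation of order three contains one of order two.) In each case $\mu=\min\{\nu,\bar\nu\}$. Let
\[
f(x)=\lambda\delta^\mu F(x/\delta),\qquad\text{where }\delta\text{ is defined by }\lambda\delta^{\mu-1}\gamma/2=\epsilon,
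\]
and where $\lambda\le1$ is a small constant. Scale the feasible set by $\delta$. Take $K=1$ in the first two cases and $K=\lceil\delta^{1-\mu/2}\rceil$ in the third. Take $R=1/\delta$ if $\nu\ge\bar\nu$, and $R=40$ otherwise.

By H.3, $f$ is the sum of a quadratic whose Hessian has norm $\cO(\lambda)$ and a function $\tilde f$. If $\nu\ge\bar\nu$, then $\|\nabla^j\tilde f\|\le\lambda C_j$ for all $j\ge2$. If $\nu<\bar\nu$, then $\|\nabla^j\tilde f\|\le\lambda C_j\delta^{\nu-j}$ for all $j\ge2$. In the latter case, with $q=\lfloor\nu\rfloor$,
\[
\|\nabla^qf(x)-\nabla^qf(y)\|\le\lambda\min\{2C_q\delta^{\nu-q},\,C_{q+1}\delta^{\nu-q-1}\|x-y\|\}=\cO(\lambda)\|x-y\|^{\nu-q}.
\]
In both cases, $f\in\cK_\nu$ for a suitable $\lambda$ depending only on $p$ and $\nu$.

Let $T=K\lfloor\Delta/(C\lambda\delta^\mu)\rfloor$, with $C$ from H.2, so that the initial gap is at most $\Delta$. For small $\epsilon$, we have $R\ge40$ and $T\ge\max\{4,K^2\}$. Moreover, $\pi_f(\delta x)\ge\lambda\delta^{\mu-1}\pi_F(x)$. This is an equality without constraints, and for a cube it holds coordinatewise, because $\lambda\delta^{\mu-2}\le1$. An $\epsilon$-critical point of $f$ thus gives a $(\gamma/2)$-critical point of $F$. By Lemma~\ref{hide}, $T-2$ evaluations do not suffice. Finally, $T$ is of order $\Delta K\delta^{-\mu}$, that is, of order $\Delta\epsilon^{-e}$.
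\end{proof}

\begin{remark}
The dimension required by Lemma~\ref{hide} grows like a tower of exponentials in $T$. For deterministic algorithms, a much smaller one suffices. Let $u_1=e_1$. After query $k$, choose $j_{k+1}\in I_{k+1}$ with $\|P_{V_k}e_{j_{k+1}}\|^2\le T/d$, and set $u_{k+1}=e_{j_{k+1}}-P_{V_k}e_{j_{k+1}}$. Define $\cT+\cG$ by replacing each $e_{j_i}$ in $\cT$ by $u_i$. The $k$th answer then depends only on $u_1,\dots,u_{k+1}$, so the construction is consistent. In Lemmas~\ref{lemI} and \ref{lemII}, we get $\|\cG\|\le CT\sqrt{T/d}$, while $\rho$ and $1/\xi$ are polynomial in $T$ and $R$. For these families, a dimension polynomial in $1/\epsilon$ is therefore enough.
\end{remark}

\section{Discussion of the complexity bounds}

\subsection{The optimal complexity}

Let $\mathcal N$ be the least integer with the following property. For every $n$, and for every closed convex $\cF$ or for $\cF=\R^n$ according to the case considered, some algorithm returns an $\epsilon$-critical point with probability at least $1/2$ after at most $\mathcal N$ evaluations of order $p$, for every $f\in\cK_\nu$ with $f(x_0)-\inf_\cF f\le\Delta$.

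\begin{theorem}\label{main}
Let $p\ge1$ and $\nu\ge2$, and let $e$ be given by \eqref{exponent}. There are $c,C>0$, depending only on $p$ and $\nu$, such that for every $\Delta>0$ and all sufficiently small $\epsilon$,
\[
c\,\Delta\,\epsilon^{-e}\le\mathcal N\le C\,\Delta\,\epsilon^{-e}.
\]
The upper bound is attained by deterministic algorithms.
\end{theorem}
\begin{proof}
The lower bound is Theorem~\ref{lower}. For $\cF=\R^n$ and $p\in\{1,2\}$, apply Theorem~\ref{Gthm} or Corollary~\ref{Ncor}, using \eqref{omegaK}, with $\beta=\mu-2$, $L=4$ and $L_1=\delta_0=1$. In all other cases $\mu\le p+1$ and $\cK_\nu\subseteq\cK_\mu$. Apply \eqref{cgt} to ARp of order $p'=\lceil\mu\rceil-1\le p$, with $\beta=\mu-p'$ and $r=p'+1$.
\end{proof}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|l|l|}
\hline
Order & $\cF=\R^n$ & General convex $\cF$\\
\hline
$p=1$ & $\frac{3\nu-2}{2\nu-2}$ for $\nu\le4$, then $\frac53$ & $2$\\
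\hline
$p=2$ & $\frac\nu{\nu-1}$ for $\nu\le4$, then $\frac43$ & $\frac\nu{\nu-1}$ for $\nu\le3$, then $\frac32$\\
\hline
$p\ge3$ & $\frac\nu{\nu-1}$ for $\nu\le p+1$, then $\frac{p+1}p$ & $\frac\nu{\nu-1}$ for $\nu\le p+1$, then $\frac{p+1}p$\\
\hline
\end{tabular}
\caption{The optimal exponent $e$ for evaluations of order $p$ and smoothness $\nu\ge2$.}\label{tab}
\end{table}

\subsection{General comments}

\begin{itemize}
\item \textbf{Universality.} Algorithm 2.1 is never given $\beta$ or $L$, and with Procedure N it is given no problem constant at all. Theorems~\ref{Nthm} and \ref{Gthm} hold for an arbitrary modulus $\omega$. Since $\omega$ is unchanged when a cubic polynomial is added to $f$, the size of the third derivative plays no role in their leading terms.
\item \textbf{The value of third derivatives.} Without constraints, evaluations of order two and three give the same complexity for every $\nu$. From then on, each further derivative improves the exponent on sufficiently smooth objectives. The construction for even $p$ in Lemma~\ref{site} needs the quartic penalty $(a^2-b)^2$ to be of degree at most $p$, which is why it excludes $p=2$.
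\item \textbf{Constraints.} The gains of Section 3 come from trial steps on both sides of a point, which may be infeasible when there are constraints. Lemma~\ref{lemII} shows that this obstacle cannot be avoided, even for simple bounds.
\item \textbf{Sharpness of ARp.} Whether \eqref{cgt} is sharp for $p\ge3$ and $r\ne p+\beta$ was left open in \cite{CGT}. Theorem~\ref{lower}, with $\nu=p+\beta$, shows that it is sharp for every $r\ge p+\beta$ and every $\beta\in[0,1]$. Indeed, no algorithm does better.
\item \textbf{Other smoothness constants.} If the bounds in \eqref{class} are multiplied by $L$, then applying Theorem~\ref{main} to $f/L$ gives the complexity $\Delta L^{e-1}\epsilon^{-e}$.
\end{itemize}

\section{Conclusions}

We have found the optimal dimension-free evaluation complexity of problem \eqref{prob}, up to constants, for every order $p\ge1$ and every smoothness $\nu\ge2$. Smoothness beyond $p+1$ is useful only for unconstrained problems, only when $p\le2$, and only up to Lipschitz third derivatives. In that range, Algorithm 2.1 exploits it fully and without logarithmic loss. In all other cases, the regularization methods of \cite{CGT} cannot be improved in order.

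We have not treated $1<\nu<2$, nor optimized the constants or their dependence on $p$. Procedure N also assumes exact linear algebra. It would be interesting to know whether the randomized lower bounds for $p\ge2$ hold in a dimension polynomial in $1/\epsilon$.

\end{document}
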